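\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cord}{Corollary D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
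\newcommand{\eps}{\varepsilon}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{A Tits alternative for Gaussian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the orbit equivalence relation of every free, strongly ergodic Gaussian action contains the orbits of a free ergodic action of the free group $\F_2$ (Theorem B). This extends the Gaboriau--Lyons solution of von Neumann's problem to actions which need not have any Bernoulli factor. When some tensor power of the representation is tempered, we prove a Tits alternative (Theorem A): \emph{every} subequivalence relation splits into a hyperfinite part and countably many parts, each of which contains the orbits of a free ergodic action of $\F_2$. This strengthens the solid ergodicity theorems of Chifan--Ioana and Boutonnet. In the last section we prove the same alternative for all free factors of Bernoulli shifts, over an arbitrary countable group.
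\end{abstract}

\maketitle

\section{Introduction}

Two theorems dominate the study of the subequivalence relations of a Bernoulli shift $\Gamma \acts [0,1]^\Gamma$. The first one, due to Chifan and Ioana \cite{CI}, applies to all of them. It says that the orbit relation is \emph{solidly ergodic}: any subrelation splits into a hyperfinite part and countably many strongly ergodic parts. The second one produces a single, remarkable, subrelation.

\begin{thm}[Gaboriau--Lyons, \cite{GL}]\label{GLthm}
If $\Gamma$ is a non-amenable countable group, the orbit relation of $\Gamma \acts [0,1]^\Gamma$ contains the orbits of a free ergodic action of $\F_2$.
\end{thm}

This is a measurable answer to von Neumann's problem on free subgroups of non-amenable groups. The two theorems are related, since the first one supplies the ergodicity in the second.

Boutonnet \cite{Bo} extended the theorem of Chifan and Ioana to Gaussian actions. He proved that the Gaussian action of an orthogonal representation $\pi$ is solidly ergodic if some tensor power of $\pi$ is tempered and $\pi$ is mixing relative to a family of amenable subgroups. Two questions remain. Does Theorem \ref{GLthm} also hold for Gaussian actions? And do the strongly ergodic parts given by solid ergodicity contain free groups? The second question concerns Bernoulli shifts as well. We answer both positively.

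\begin{defn}\label{deftits}
A probability measure preserving (\emph{p.m.p.}) equivalence relation $\cR$ on $(Y,\mu)$ satisfies the \emph{Tits alternative} if for every subequivalence relation $\cS \subset \cR$ there is a finite or countable partition $Y = Y_0 \sqcup Y_1 \sqcup \cdots$ into $\cS$-invariant measurable sets such that:
\begin{itemize}
\item $\cS|_{Y_0}$ is hyperfinite;
\item for $n \geq 1$, $\cS|_{Y_n}$ contains the orbits of a free ergodic action of $\F_2$ on $Y_n$.
\end{itemize}
\end{defn}

\begin{thma}
Let $\pi$ be a faithful orthogonal representation of a countable group $\Gamma$. Assume that some tensor power of $\pi$ is tempered. Then the orbit relation of the Gaussian action associated with $\pi$ satisfies the Tits alternative.
\end{thma}

Faithfulness just means that the action is free. The Tits alternative implies solid ergodicity (Remarks \ref{finalrems}), so Theorem A contains Theorem \ref{GLthm} and, for free actions, the ergodic decomposition theorems of \cite{CI} and \cite{Bo}. No mixing condition is needed.

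For the orbit relation itself, temperedness can be dropped. Recall that $\pi$ is \emph{non-amenable} in the sense of Bekka \cite{Be} if $\pi \otimes \pi$ has no almost invariant vectors. This holds as soon as the Gaussian action is strongly ergodic (Remarks \ref{finalrems}).

\begin{thmb}
Let $\pi$ be a faithful, non-amenable orthogonal representation of a countable group $\Gamma$. Then the orbit relation of the Gaussian action associated with $\pi$ contains the orbits of a free ergodic action of $\F_2$.
\end{thmb}

Here are some faithful representations to which these results apply.
\begin{itemize}
\item Theorem A covers the strongly $\ell^p$ representations considered in \cite{Bo}, and the representations $\ell^2(I)$ for actions $\Gamma \acts I$ with amenable stabilizers.
\item Theorem B covers $\ell^2(I)$ for any action $\Gamma \acts I$ without invariant mean, whatever the stabilizers. It also covers every weakly mixing representation of a group with property (T).
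\end{itemize}

In the last section we pass to factors.

\begin{thmc}
Assume that $\pi$ is mixing. Then Theorems A and B remain true if the Gaussian action is replaced by any of its free factors. In particular, for every countable group, the orbit relation of every free factor of a Bernoulli shift satisfies the Tits alternative.
\end{thmc}

As far as we know, the Tits alternative is new already for the shift $\Gamma \acts \{0,1\}^\Gamma$. At the level of von Neumann algebras we obtain the following complement to \cite[Theorem B]{Bo}.

\begin{cord}
Let $\Gamma \acts Y$ be one of the actions for which Theorem A or Theorem C gives the Tits alternative, and let $L^\infty(Y) \subset Q \subset L^\infty(Y) \rtimes \Gamma$ be an intermediate von Neumann algebra. There are central projections $p_n \in Q$ with sum $1$ such that $p_0Q$ is hyperfinite and, for $n \geq 1$, $p_nQ$ is a factor which contains a subfactor of the form $p_nL^\infty(Y) \rtimes \F_2$. In particular, $Q$ is either hyperfinite or contains a (possibly non-unital) copy of $L\F_2$.
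\end{cord}

Theorem \ref{GLthm} has been reproved and extended several times. Other proofs are due to Kun \cite{Ku} and Thom \cite{Th}. Bowen, Hoff and Ioana \cite{BHI} proved it for the Bernoulli extension of any non-amenable ergodic relation. Bowen \cite{Bow} proved it for Bernoulli shifts of arbitrarily small entropy and hence, by Seward's theorem \cite{Se}, for all free ergodic actions of positive Rokhlin entropy. Whether it holds for an arbitrary non-amenable relation was asked in \cite{GL} (see also \cite[Section 28]{KM}); we do not address the question in that generality.

All these works start from a graph and a family of independent random variables which is independent of that graph. Neither kind of independence is available to us. A Gaussian action may have no positive entropy \cite{Ha}, and it may even be rigid, in which case it has no Bernoulli factor. And an arbitrary subrelation depends on all the randomness that the action has to offer.

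\subsection*{About the proofs of the main theorems}
We choose a graph of small spectral radius in the subrelation and keep a sparse set of its edges, selected by a rapidly oscillating function of the Gaussian field. Two observations replace independence.

First, independence is only needed along special paths. Call a path \emph{bad} if the field is too correlated at its two endpoints; cycles are bad. Spectral gap makes bad paths exponentially rare. To destroy all of them it is enough to destroy the minimal ones, and along a minimal bad path the field is nearly independent. A first moment estimate then shows that deleting a few edges leaves a forest.

Second, the graph is measurable, so it hardly changes when a little noise is added to the field, whereas the selecting function is completely randomized. Some errors do occur along a long path. Jensen's inequality converts them into a small perturbation of an operator, which does not affect the spectral radius estimate.

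Several ingredients are borrowed. Counting cycles with the spectral radius goes back to \cite{BS,PS} and is used in \cite{GL,Ku}. The deletion of short cycles is Erd\H{o}s's classical argument. For short paths we color a fine partition at random, as in \cite{AW}. Ergodicity comes from Popa's spectral gap argument \cite{Po}, as in \cite{CI,Bo}, with hypercontractivity in place of intertwining techniques.

\subsection*{Structure of the article}
Section 2 collects preliminaries. Section 3 contains the construction of the forest (Theorem \ref{forest}) and of an ergodic component of it (Proposition \ref{atom}). Theorems A and B and Corollary D are proved in Section 4. Section 5 deals with factors.

\section{Preliminaries}

\subsection{Terminology, notations and conventions}

Probability spaces are standard, Hilbert spaces are separable, and null sets are ignored. The group $\Gamma$ is countable and infinite, with unit $e$ and regular representation $\lambda$. Orthogonal representations are complexified when needed. A representation is \emph{tempered} if it is weakly contained in $\lambda$. By \cite{Be}, the tensor product of a non-amenable representation with an arbitrary representation has no almost invariant vectors, and so is again non-amenable.

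Given a free p.m.p.\ action $\Gamma \acts (Y,\mu)$, we write $\cR_Y$ for its orbit relation. If $\cS \subset \cR_Y$ and $Z \subset Y$, then $[\cS|_Z]$ is the full group of the restriction of $\cS$ to $Z$. For $\theta \in [\cS|_Z]$ and $y \in Z$ we define $c(\theta,y) \in \Gamma$ by $\theta(y) = c(\theta,y)y$.

Graphs are always measurable. The \emph{edge measure} of a graph is $\frac12 \int \deg \, d\mu$. A \emph{forest} is a graph without cycles; its edge measure is the cost of the relation that it generates \cite{Ga}. The next statement is the last step in the proof of Theorem \ref{GLthm}. It rests on a theorem of Hjorth \cite{Hj}.

\begin{prop}[\cite{GL}]\label{cost}
An ergodic p.m.p.\ equivalence relation which is generated by a forest of finite edge measure $>1$ contains the orbits of a free ergodic action of $\F_2$.
\end{prop}

\subsection{Gaussian actions and noise}

Let $\pi : \Gamma \to \mathcal{O}(H)$ be an orthogonal representation. We assume that $H$ is infinite dimensional. Nothing is lost: a finite dimensional representation is amenable, and if it has a tempered tensor power then $\Gamma$ is amenable and all the relations considered are hyperfinite.

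Fix an orthonormal basis $(e_a)_{a \geq 1}$ of $H$. Let $X = \R^\N$ with the standard Gaussian measure $\mu_X$, and put $x(\xi) = \sum_a \langle \xi, e_a\rangle x_a$ for $\xi \in H$. The \emph{Gaussian action} $\Gamma \acts X$ is defined by $(gx)(\xi) = x(\pi(g)^{-1}\xi)$. It is free if and only if $\pi$ is faithful. For $\pi = \lambda$ it is the Bernoulli shift with non-atomic base.

Let $(\Omega,\PP) = (X,\mu_X) \times (X,\mu_X)$, with the diagonal action. For $\omega = (x',x'') \in \Omega$ and $0 < t < 1$, put
\[ x_t = \sqrt{1-t}\; x' + \sqrt{t}\; x''. \]
The map $\omega \mapsto x_t$ is equivariant and measure preserving. Let $P_t f(x') = \E(f(x_t) \mid x')$ be the Ornstein--Uhlenbeck operator. We use three classical facts.
\begin{enumerate}[(a)]
\item For every measurable $B \subset X$, $\PP(\one_B(x_t) \neq \one_B(x')) \to 0$ as $t \to 0$.
\item $\Vert P_t f \Vert_2 < \Vert f \Vert_2$ if $f$ is not constant.
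\item $\Vert P_t f \Vert_2 \leq \Vert f \Vert_{2-t}$ (Nelson's hypercontractivity theorem \cite{Ne}).
\end{enumerate}

From now on, $\Gamma \acts (Y,\mu)$ is a free factor of the Gaussian action, with factor map $\varpi : X \to Y$. When $t$ is given and we work on $\Omega$, we write
\[ y = \varpi(x_t), \qquad y' = \varpi(x'). \]
The reader may take $Y = X$ until Section 5.

\subsection{Spectral gap along a subrelation}

Let $\sigma$ be a unitary representation of $\Gamma$ on $\cH$. For $\theta \in [\cR_Y|_Z]$ define a unitary $\sigma_\theta$ on $L^2(Z,\cH)$ by
\[ (\sigma_\theta \xi)(\theta y) = \sigma(c(\theta,y)) \xi(y). \]
We extend it by $0$ to $L^2(Y,\cH)$. In particular each $s \in \Gamma$, viewed in $[\cR_Y]$, gives a unitary $\sigma_s$ on $L^2(Y,\cH)$.

\begin{defn}\label{defgap}
We say that $\sigma$ has \emph{spectral gap along} $\cS \subset \cR_Y$ if there are a set $Z$ of positive measure and $\theta_1,\dots,\theta_d \in [\cS|_Z]$ such that $\Vert \sum_i \sigma_{\theta_i} \Vert < d$.
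\end{defn}

Replacing the $\theta_i$ by all their products of a given length, we can make $d$ as large, and $\Vert \sum_i \sigma_{\theta_i}\Vert / d$ as small, as we wish.

\begin{lem}\label{gap}
\begin{enumerate}
\item A tempered representation has spectral gap along every subrelation which is not hyperfinite.
\item A finite direct sum of non-amenable representations has spectral gap along $\cR_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A relation is an increasing union of relations generated by graphs of bounded degree. So if $\cS$ is not hyperfinite, it contains a non-hyperfinite graph of bounded degree. By Kaimanovich's theorem \cite{Ka}, there is a set $Z$ of positive measure such that the components of the graph induced on $Z$ have isoperimetric constants bounded away from $0$. Partition the edges of the induced graph into finitely many matchings, view these as involutions of $Z$, and add as many copies of the identity. We get $\theta_1,\dots,\theta_d \in [\cS|_Z]$. By Cheeger's inequality, $\sum_i \theta_i$ has norm at most some $d' < d$ on the $\ell^2$-space of each component. Since $L^2(Z,\ell^2\Gamma)$ is a direct integral of sums of such spaces, $\Vert \sum_i \lambda_{\theta_i}\Vert \leq d'$.

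For a finite set $S \subset \Gamma$, let $T_S^\sigma = \sum_i \sigma_{\theta_i} \one_{\{c(\theta_i,\cdot) \in S\}}$. This operator has the form $\sum_{s \in S} A_s \otimes \sigma(s)$, with $A_s$ independent of $\sigma$. So $\Vert T^\sigma_S\Vert \leq \Vert T_S^\lambda \Vert$ if $\sigma$ is tempered, and $\Vert T_S^\lambda\Vert \leq d'$ because all the kernels are non-negative. As $S$ increases to $\Gamma$, $T_S^\sigma$ converges strongly to $\sum_i \sigma_{\theta_i}$.

(2) The representation $s \mapsto \sigma_s$ on $L^2(Y) \otimes \cH$ has no almost invariant vectors. So we can take $Z = Y$ and let the $\theta_i$ run through a large finite subset of $\Gamma$ containing $e$.
\end{proof}

We denote by $\cC(\sigma)$ the set of finite or countable convex combinations of those coefficients $g \mapsto \langle \sigma(g)\xi,\xi'\rangle$, with $\Vert \xi\Vert = \Vert \xi'\Vert = 1$, which are \emph{non-negative} on $\Gamma$.

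\begin{lem}\label{paths}
Let $T = \sum_{l} \alpha_l \sigma_{\theta_l}$ be a finite sum, with $\alpha_l \geq 0$ and $\theta_l \in [\cR_Y|_{Z_l}]$. Put
\[ a(s,y) = \sum_l \alpha_l \one\{y \in Z_l,\ c(\theta_l,y) = s\}. \]
Let $Z$ be a set containing all the $Z_l$. Then for $\phi \in \cC(\sigma)$ and $m \geq 1$,
\[ \int_Z \sum_{s_1,\dots,s_m \in \Gamma} \Big( \prod_{j=1}^m a(s_j, g_{j-1}y) \Big) \phi(g_m) \, d\mu(y) \leq \mu(Z) \Vert T\Vert^m, \]
where $g_0 = e$ and $g_j = s_j \cdots s_1$.
\end{lem}

\begin{proof}
If $\phi(g) = \langle \sigma(g)\xi,\xi'\rangle$, the left hand side is $\langle T^m (\one_Z \otimes \xi), \one_Z \otimes \xi'\rangle$.
\end{proof}

\section{Forests in subrelations with spectral gap}

Throughout this section we fix an integer $k \geq 1$, and we put $K = 3 \cdot 32^{2k}$.

\subsection{Labels}

We measure correlations with the symmetric function
\[ \psi_0(g) = 4 \sum_{a,b \geq 1} 2^{-a-b} \, \vert \langle \pi(g)e_a,e_b\rangle \vert . \]
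It satisfies $\vert\langle \pi(g)e_1,e_1\rangle\vert \leq \psi_0(g) \leq 4$. For $m \geq 1$ let $B^0_m = \{g \in \Gamma : \psi_0(g) > 8^{-m}\}$. This set contains $e$. By convexity,
\[ \tag{3.a} \one_{B_m^0} \leq 32^{2km} \phi_0, \qquad \text{where } \phi_0(g) = \sum_{a,b} 2^{-a-b} \langle \pi(g)e_a,e_b\rangle^{2k}. \]
Note that $\phi_0 \in \cC(\pi^{\otimes 2k})$.

The next definition isolates what we need in place of independent random variables.

\begin{defn}\label{deflabels}
Let $\sigma$ be a unitary representation of $\Gamma$. We say that $Y$ \emph{has $\sigma$-labels} if the following holds. For all $t \in (0,1)$, $Q \geq 2$, $\eps > 0$, and every finite symmetric set $S \subset \Gamma$ containing $e$, there are measurable maps
\[ U : Y \to \Z/Q\Z, \qquad U' : \Omega \to (\Z/Q\Z) \cup \{*\}, \]
and sets $B_m \subset \Gamma$ containing $B^0_m$, for $m \geq 1$, such that:
\begin{enumerate}[(L1)]
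\item $\PP(U' \neq U(y)) \leq \eps$.
\item For each $m$ there is $\phi_m \in \cC(\sigma)$ with $\one_{B_m} \leq K^m \phi_m$ on $S^m$.
\item Let $g_0,\dots,g_n \in \Gamma$ satisfy $g_jg_i^{-1} \notin B_{j-i}$ for all $i < j$. Then for every $J \subset \{0,\dots,n\}$ and all $a_j \in \Z/Q\Z$,
\[ \PP\big( U'(g_j\omega) = a_j \text{ for all } j \in J \mid x' \big) \leq (2/Q)^{\vert J\vert}. \]
\end{enumerate}
\end{defn}

\begin{lem}\label{labelsX}
If $\pi$ is faithful, then $X$ has $\pi^{\otimes 2k}$-labels.
\end{lem}

\begin{proof}
Let $G$ be a centered Gaussian variable of variance $t/2$. Choose $N$ so large that $\PP(\lfloor N(G+u) \rfloor \equiv a \bmod Q) \leq 2/Q$ for all $u \in \R$ and all $a$. Put
\[ U(x) = \lfloor N x(e_1)\rfloor \bmod Q, \qquad U'(\omega) = U(x_t), \qquad B_m = B_m^0. \]
Then (L1) is trivial and (L2) follows from (3.a).

Take $g_0,\dots,g_n$ as in (L3) and let $\xi_j = \pi(g_j)^{-1}e_1$. For $i \neq j$ we have $\vert\langle \xi_i,\xi_j\rangle\vert \leq 8^{-\vert i-j\vert}$. So the Gram matrix of the $\xi_j$ is within $2/7$ of the identity in norm, and in particular is at least $1/2$. Given $x'$, the vector $(x_t(\xi_j))_j$ is therefore Gaussian with covariance at least $t/2$. It has the law of $(G_j + u_j)_j$, where the $G_j$ are independent copies of $G$ and the random vector $(u_j)_j$ is independent of them. Conditioning on $(u_j)_j$ gives (L3).
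\end{proof}

\subsection{Construction of the forest}

\begin{thm}\label{forest}
Assume that $Y$ has $\sigma$-labels and that $\sigma$ has spectral gap along $\cS \subset \cR_Y$. Then there are a set $E \subset Y$ of positive measure, a finite set $S \subset \Gamma$ and a forest $\cF \subset \cS|_E$ such that:
\begin{enumerate}
\item every edge of $\cF$ has the form $(y,sy)$ with $s \in S$;
\item every point of $E$ has degree at least $3$;
\item if $y$ and $gy$ are at distance $m \geq 1$ in $\cF$, then $\psi_0(g) \leq 8^{-m}$.
\end{enumerate}
\end{thm}

\begin{proof}
{\sc Step 1.} Choice of the parameters.

Put $\rho = 1/(400K)$. Choose $Z$ of positive measure, $d \geq 8$ and $\theta_1,\dots,\theta_d \in [\cS|_Z]$ with $\Vert \sum_i \sigma_{\theta_i}\Vert \leq \rho d$. Write
\[ \theta_{-i} = \theta_i^{-1}, \qquad I = \{\pm 1,\dots,\pm d\}, \qquad D = 2d, \qquad c_i(y) = c(\theta_i,y). \]
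The operator $T_0 = \sum_{i \in I} \sigma_{\theta_i}$ has norm at most $\rho D$. Let $q = \lfloor d/4 \rfloor$ and $p = 1/q$, so that $pd \geq 4$ and $pD \leq 16$. We now make the following choices, in this order.
\begin{enumerate}[(i)]
\item A finite symmetric set $S \ni e$ such that
\[ \mu\{y \in Z : c_i(y) \notin S \text{ for some } i \in I\} \leq \mu(Z)/(4D). \]
\item The number $\eta = \rho/\vert S\vert$, and $\eps \in (0,1)$ such that $(\eta p)^{-\eps} \leq 2$.
\item An integer $m_0 \geq 1$ such that $q\, 2^{-m_0} \leq \mu(Z)/4$.
\item A finite partition $\cP$ of $Y$ with the following property. If $Z_1$ is the set of $y \in Z$ such that two distinct points of $S^{m_0}y$ lie in the same atom, then $m_0D^{m_0}\mu(Z_1) \leq \mu(Z)/4$. We write $\cP(y)$ for the atom containing $y$.
\item A number $t$, and then $U$, $U'$, $(B_m)$ as in Definition \ref{deflabels} for $t$, $Q = q^d$ and $S$, such that the event
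\[ \cA = \big\{ y,y' \in Z, \ \ c_i(y') = c_i(y) \text{ for all } i \in I, \ \ \cP(y') = \cP(y), \ \ U' = U(y) \big\} \subset \Omega \]
satisfies $\PP(\{y \in Z\} \setminus \cA) \leq \eps\mu(Z)/(4D)$.
\end{enumerate}
Choice (iv) is possible because fine partitions separate points. Choice (v) is possible by fact (a) of Section 2.2 and by (L1). We identify the \emph{set} $\Z/Q\Z$ with $\{1,\dots,q\}^d$, so that $U = (U_1,\dots,U_d)$, and similarly for $U'$ when $U' \neq *$.

Call a point $y \in Z$ \emph{stable} if $c_i(y) \in S$ for all $i \in I$ and $\PP(\cA \mid y) \geq 1 - \eps$. By (i), (v) and Markov's inequality, the unstable points of $Z$ have measure at most $\mu(Z)/(2D)$.

\medskip
{\sc Step 2.} The percolation.

Consider the multigraph on $Z$ which has, for $y \in Z$ and $1 \leq i \leq d$, an edge $[y,i]$ joining $y$ to $\theta_i y$. We call $y$ the \emph{owner} of this edge. A set of edges is measured by summing over $i$ the measures of the corresponding sets of owners.

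Let $R_i(C)$, for $1 \leq i \leq d$ and $C \in \cP$, be independent random variables, uniform in $\{1,\dots,q\}$ and independent of everything else. Declare the edge $[y,i]$ \emph{open} if both of its endpoints are stable and
\[ U_i(y) = R_i(\cP(y)). \]
The edges with an unstable endpoint have measure at most $\mu(Z)/2$. So the expected measure of the set of open edges is at least
\[ \tag{3.b} pd\,\mu(Z) - \mu(Z)/2 \geq \tfrac72 \mu(Z). \]

A \emph{path} of length $m \geq 1$ is given by a point $y_0 \in Z$ and indices $i_1,\dots,i_m \in I$ with $i_{j+1} \neq -i_j$. Its vertices are $y_j = \theta_{i_j}y_{j-1}$. Its $j$-th edge is $[y_{j-1},i_j]$ if $i_j > 0$, and $[y_j,-i_j]$ if $i_j < 0$. We write
\[ s_j = c_{i_j}(y_{j-1}), \qquad g_0 = e, \qquad g_j = s_j\cdots s_1, \]
so that $y_j = g_jy_0$. The path is \emph{open} if all of its edges are open; in that case all the $s_j$ belong to $S$. It is \emph{bad} if $g_m \in B_m$. It is \emph{minimal bad} if moreover
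\[ \tag{3.c} g_jg_i^{-1} \notin B_{j-i} \quad \text{ for all } i<j \text{ with } (i,j) \neq (0,m). \]
Every bad path contains a minimal bad subpath. Since $e$ belongs to every $B_n$, the vertices of a minimal bad path are distinct, except that $y_m$ may be equal to $y_0$. As the path does not backtrack, its $m$ edges are distinct.

Let $N_m$ be the integral over $y_0 \in Z$ of the number of open minimal bad paths of length $m$ which start at $y_0$. It is a function of $R$.

\medskip
{\sc Step 3.} Short paths: the expectation of $\sum_{m \leq m_0} N_m$ is at most $\mu(Z)/2$.

The paths which start in $Z_1$ contribute at most $m_0D^{m_0}\mu(Z_1) \leq \mu(Z)/4$. Consider a minimal bad path of length $m \leq m_0$ which starts outside $Z_1$ and has stable vertices. Distinct edges of this path involve distinct variables $R_i(C)$, so it is open with probability $p^m$. By (L2) and Lemma \ref{paths} applied to $T_0$, the integral over $Z$ of the number of bad paths of length $m$ with all $s_j \in S$ is at most $K^m(\rho D)^m\mu(Z)$. So these paths contribute at most
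\[ \sum_{m \geq 1} (K\rho\, pD)^m \mu(Z) \leq \sum_{m \geq 1} 25^{-m}\mu(Z) \leq \mu(Z)/4. \]

\medskip
{\sc Step 4.} Long paths: $N_m \leq q\,2^{-m}$ for every $m$ and every value of $R$.

Fix $R$. Fix also a word $w = (i_1,s_1,\dots,i_m,s_m) \in (I \times S)^m$ such that $i_{j+1} \neq -i_j$, $g_m \in B_m$, and (3.c) holds. Let $Y_w$ be the set of points of $Z$ at which an open path with this data starts. Then $N_m = \sum_w \mu(Y_w)$.

For $i \in I$, $s \in S$ and $z \in Y$, put
\[ b(i,s,z) = \one\{z \in Z,\ c_i(z) = s\} + \eta. \]
For $1 \leq j \leq m-1$, put $h_j = g_{j-1}$ if $i_j > 0$ and $h_j = g_j$ if $i_j < 0$. So the $j$-th edge of the path starting at $y$ is $[h_jy,\vert i_j\vert]$. Define the events
\[ O_j = \big\{ U'(h_j\omega) \neq * \ \text{ and } \ U'_{\vert i_j\vert}(h_j\omega) = R_{\vert i_j\vert}(\cP(h_jy')) \big\} \subset \Omega, \]
and the positive function
\[ W(\omega) = \prod_{j=1}^m b(i_j,s_j,g_{j-1}y') \; \prod_{j=1}^{m-1} (\one_{O_j} + p). \]
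We estimate $\E(W)$ by conditioning first on $y$ and then on $x'$.

Suppose that $y \in Y_w$. Each vertex $g_jy$ is stable, so $\PP(g_j\omega \in \cA \mid y) \geq 1-\eps$ by equivariance. The $j$-th factor in the first product is at least $1$ when $g_{j-1}\omega \in \cA$, and is always at least $\eta$. The $j$-th factor in the second product is at least $1$ when $h_j\omega \in \cA$, and is always at least $p$. Jensen's inequality and (ii) give
\[ \E(W \mid y) \geq \exp \E(\log W \mid y) \geq (\eta p)^{\eps m} \geq 2^{-m}. \]
Hence
\[ \tag{3.d} \mu(Y_w) \leq 2^m\, \E(W). \]

Now condition on $x'$. The first product and the values $R_{\vert i_j\vert}(\cP(h_jy'))$ become constants. By (3.c), the elements $g_0,\dots,g_{m-1}$ satisfy the hypothesis of (L3), and all the $h_j$ are among them. Moreover the pairs $(h_j,\vert i_j\vert)$ are distinct. Let $J \subset \{1,\dots,m-1\}$, and let $n \leq \vert J\vert$ be the number of distinct elements $h_j$ with $j \in J$. The event $\bigcap_{j \in J} O_j$ allows exactly $Q^np^{\vert J\vert}$ values for the corresponding $n$ labels. By (L3), its conditional probability is at most $2^np^{\vert J\vert} \leq (2p)^{\vert J\vert}$. Expanding the second product, we get
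\[ \tag{3.e} \E(W) \leq (3p)^{m-1} \int_Y \prod_{j=1}^m b(i_j,s_j,g_{j-1}z) \, d\mu(z). \]

It remains to sum over $w$. Consider the operator
\[ T_1 = T_0 + \eta D \sum_{s \in S} \sigma_s, \qquad \Vert T_1\Vert \leq \rho D + \eta D \vert S\vert = 2\rho D. \]
Its kernel in the sense of Lemma \ref{paths} is equal to $\sum_{i \in I} b(i,s,z)$ for $s \in S$. By (L2), each of our words satisfies $1 \leq K^m\phi_m(g_m)$. Since $\phi_m \geq 0$, we can insert this factor in (3.e) and then sum over all words. Lemma \ref{paths}, applied on the whole of $Y$, gives
\[ N_m \leq 2^m (3p)^{m-1} K^m (2\rho D)^m \leq q\,(12 K\rho\, pD)^m \leq q\,2^{-m}. \]

\medskip
{\sc Step 5.} Deletion and pruning.

By Steps 3 and 4 and by (iii), the expectation of $\sum_{m \geq 1} N_m$ is at most $\frac34\mu(Z)$. Delete the first edge of every open minimal bad path. The deleted edges have measure at most $\sum_m N_m$. By (3.b), for some value of $R$ the remaining open edges have measure greater than $2\mu(Z)$. Fix this value.

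The remaining multigraph contains no bad path. Since the action is free, a closed path has $g_m = e$ and is bad. So there are no loops, multiple edges or cycles, and we have a forest contained in $\cS|_Z$. It satisfies (1). It satisfies (3) because $B_m \supset B^0_m$.

Finally, remove all the vertices of degree at most $2$, with their edges, and repeat this operation countably many times. Each removed vertex takes at most two edges with it, so the removed edges have measure at most $2\mu(Z)$. The set $E$ of surviving vertices therefore has positive measure. As the degrees are finite, the surviving forest $\cF$ satisfies (2).
\end{proof}

\subsection{Existence of an ergodic component}

Property (3) forces all the Gaussian variables to decorrelate along $\cF$. We turn this into a Poincar\'e inequality.

\begin{prop}\label{atom}
Let $E$ and $\cF$ be as in Theorem \ref{forest}. There is an $\cF$-invariant set $E' \subset E$ of positive measure on which $\cF$ is ergodic.
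\end{prop}

\begin{proof}
Let $\mathcal K$ be the space of square integrable functions $h$ on $\{\omega \in \Omega : y' \in E\}$ such that $\E(h \mid x') = 0$. We equip it with the measure $\deg(y')\,d\PP$. The simple random walk on $\cF$ defines a self-adjoint contraction $M$ of $\mathcal K$:
\[ (Mh)(\omega) = \frac{1}{\deg(y')} \sum_{s \,:\, (y',sy') \in \cF} h(s\omega). \]

\emph{Claim.} $\Vert M\Vert \leq r$, where $r = 2\sqrt2/3 < 1$.

Let $h(\omega) = f(x')h_0(x'')$, where $f$ is bounded and $h_0$ is a non-constant product of Hermite polynomials in finitely many coordinates. Such functions span a dense subspace of $\mathcal K$. By Wick's formula, $\vert\langle h_0 \circ g,h_0\rangle\vert \leq C\psi_0(g)$ for some $C$ depending on $h_0$. Let $d_n$ be the distance between the positions of the walk at times $0$ and $n$. All degrees are at least $3$, so each step goes towards the starting point with probability at most $1/3$. Hence each step multiplies the expectation of $2^{-d_n/2}$ by at most $\frac13\sqrt2 + \frac23 \cdot \frac1{\sqrt2} = r$. By property (3), $\vert\langle M^nh,h\rangle\vert \leq C'r^n$ for all $n$. So the spectral measure of $h$ is supported in $[-r,r]$, and the claim follows.

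Now let $E_1,\dots,E_n$ be any finite partition of $E$ into $\cF$-invariant sets. For $t \in (0,1)$, put $H_l(\omega) = \one_{E_l}(y)$. If $(y,sy) \in \cF$ then $H_l(s\omega) = H_l(\omega)$ for all $l$. In any case $\sum_l \vert H_l(s\omega) - H_l(\omega)\vert^2 \leq 2$. Subtracting the conditional expectation given $x'$ does not increase the Dirichlet form of the walk. So the claim gives
\begin{align*}
(1-r) \sum_l \E\big( \one_E(y') \, \vert H_l - \E(H_l \mid x')\vert^2 \big)
& \leq \frac12 \sum_l \sum_{s \in S} \E\big( \one_{\cF}(y',sy') \, \vert H_l(s\omega) - H_l(\omega)\vert^2 \big) \\
& \leq \sum_{s \in S} \PP\big( (y',sy') \in \cF, \ (y,sy) \notin \cF \big).
\end{align*}
The last sum does not depend on the partition, and it tends to $0$ with $t$. Also $\sum_l \E(\one_E(y')H_l^2) = \PP(y \in E,\ y' \in E)$ tends to $\mu(E)$. So there is $t$ such that, for every invariant partition,
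\[ \frac{\mu(E)}{2} \leq \sum_l \Vert \E(H_l \mid x')\Vert_2^2 = \sum_l \Vert P_t(\one_{E_l} \circ \varpi)\Vert_2^2 \leq \sum_l \mu(E_l)^{2/(2-t)}. \]
The last inequality is hypercontractivity. Thus $\max_l \mu(E_l) \geq 2^{-(2-t)/t}$ for every invariant partition, and the algebra of invariant subsets of $E$ has an atom.
\end{proof}

\begin{cor}\label{freegroup}
Assume that $Y$ has $\sigma$-labels and that $\sigma$ has spectral gap along $\cS \subset \cR_Y$. Then there is an $\cS$-invariant set $Y'$ of positive measure such that $\cS|_{Y'}$ contains the orbits of a free ergodic action of $\F_2$ on $Y'$.
\end{cor}

\begin{proof}
Take $\cF$ and $E'$ as above, and let $Y'$ be the $\cS$-saturation of $E'$. Join each point of $Y' \setminus E'$, in a measurable way, to one point of $E'$ in its $\cS$-class. Together with $\cF|_{E'}$, these edges form an ergodic forest on $Y'$. Its edge measure is finite and is at least $\frac32\mu(E') + \mu(Y' \setminus E') > \mu(Y')$. Normalize the measure on $Y'$ and apply Proposition \ref{cost}.
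\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem A]
Choose $k$ such that $\pi^{\otimes k}$ is tempered. Then $\sigma = \pi^{\otimes 2k}$ is tempered, and $X$ has $\sigma$-labels by Lemma \ref{labelsX}.

Let $\cS \subset \cR_X$. Take a maximal family $(Y_n)_{n \geq 1}$ of disjoint $\cS$-invariant sets of positive measure on each of which $\cS$ contains the orbits of a free ergodic action of $\F_2$. Let $Y_0$ be the complement of their union. Let $\cS_0$ be the relation which agrees with $\cS$ on $Y_0$ and is trivial elsewhere. If $\cS_0$ were not hyperfinite, $\sigma$ would have spectral gap along $\cS_0$, by Lemma \ref{gap}(1). Corollary \ref{freegroup} would then give one more set, necessarily contained in $Y_0$. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $k = 1$. The representation $\sigma = \pi \otimes \pi$ is non-amenable, so it has spectral gap along $\cR_X$ by Lemma \ref{gap}(2). By Lemma \ref{labelsX}, Corollary \ref{freegroup} applies. Since $\pi$ is non-amenable it is weakly mixing, so the Gaussian action is ergodic and $Y' = X$.
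\end{proof}

\begin{proof}[Proof of Corollary D]
The algebra $Q$ is the von Neumann algebra of a subrelation $\cS \subset \cR_Y$ (see \cite{Dy}). Take $p_n = \one_{Y_n}$, where $(Y_n)$ is the partition given by the Tits alternative. For $n \geq 1$ the relation $\cS|_{Y_n}$ is ergodic, so $p_nQ$ is a factor. It contains the crossed product of the free ergodic action $\F_2 \acts Y_n$.
\end{proof}

\begin{rems}\label{finalrems}
1) The Tits alternative implies solid ergodicity. Indeed, let $Q_0 \subset L^\infty(Y)$ be diffuse. Its relative commutant in $L\cR_Y$ is the algebra of a subrelation which has no ergodic component of positive measure. So this subrelation is hyperfinite, and the criterion of \cite[Proposition 6]{CI} applies. It follows that the actions of $\F_2$ in Theorem A are automatically strongly ergodic.

2) If the Gaussian action is strongly ergodic then $\pi$ is non-amenable. Otherwise $\pi \otimes \pi$ has almost invariant unit vectors. Viewing them as Hilbert--Schmidt operators and taking absolute values, we may assume that they are symmetric. They define almost invariant functions of mean $0$ and norm $1$ in the second Wiener chaos. These functions are bounded in $L^4$, which is incompatible with strong ergodicity. So Theorem B applies to every free, strongly ergodic Gaussian action.
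\end{rems}

\section{An adaptation to the case of factors}

\subsection{Labels on a factor}

Section 3 was written for an arbitrary free factor $Y$, but the function $U$ of Lemma \ref{labelsX} need not be defined on $Y$. We build another one by adding many translates of an indicator function. This is where the approximation (L1) and the symbol $*$ are useful.

We need an elementary comparison between Gaussian measures. Let $\gamma_n$ be the standard Gaussian measure on $\R^n$.

\begin{lem}\label{compare}
For all $n \geq 1$ and $\beta > 0$ there is $\delta \in (0,1)$ with the following property. Let $l \geq 1$, and let $(G_1,\dots,G_l)$ be a centered Gaussian vector in $(\R^n)^l$ whose covariance matrix is within $\delta$ of the identity in operator norm. Then for all Borel sets $C_1,\dots,C_l \subset \R^n$,
\[ \PP(G_j \in C_j \text{ for all } j) \leq \prod_{j=1}^l (1+\beta)(\gamma_n(C_j) + \beta). \]
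\end{lem}

\begin{proof}
The density of the vector is at most $\big(\frac{1+\delta}{1-\delta}\big)^{nl/2}$ times the density of a vector with independent centered Gaussian coordinates of variance $1+\delta$. It suffices to choose $\delta$ such that $\big(\frac{1+\delta}{1-\delta}\big)^{n/2} \leq 1+\beta$, and such that the Gaussian measure of variance $1+\delta$ on $\R^n$ is within $\beta$ of $\gamma_n$ in total variation.
\end{proof}

Let $\Gamma_f$ be the union of the finite conjugacy classes of $\Gamma$. It is an amenable normal subgroup, so the quasi-regular representation $\lambda_{\Gamma/\Gamma_f}$ is tempered. The function $\one_{\Gamma_f}$ is one of its coefficients.

\begin{prop}\label{labelsY}
Assume that $\pi$ is mixing. Then every free factor $Y$ of the Gaussian action has $\sigma$-labels, for $\sigma = \pi^{\otimes 2k} \oplus \lambda_{\Gamma/\Gamma_f}$.
\end{prop}

\begin{proof}
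Let $t$, $Q$, $\eps$ and $S$ be given.

\medskip
{\sc Step 1.} Choice of the parameters.

Fix $B \subset Y$ with $0 < \mu(B) < 1$, and let $f = \one_B \circ \varpi$. Since $\Vert P_tf\Vert_2^2 < \Vert f\Vert_2^2 = \int P_tf$, the function $P_tf$ does not take only the values $0$ and $1$. So there is $c > 0$ with $\mu_X(2c \leq P_tf \leq 1-2c) \geq 3c$. Choose an integer $L$ so large that:
\begin{itemize}
\item among $L$ independent events of probability at least $2c$, at least $cL$ occur with probability at least $1-\eps/4$;
\item a sum of $L$ independent $\{0,1\}$-valued variables, at least $cL$ of which have their mean in $[c,1-c]$, falls in any given class modulo $Q$ with probability at most $3/(2Q)$.
\end{itemize}
The second condition can be met because the non-trivial Fourier coefficients of such a sum on $\Z/Q\Z$ decay exponentially in $L$.

Next choose $f_0 : X \to \{0,1\}$, depending only on the first $\ell$ coordinates for some $\ell$, with $\Vert f - f_0\Vert_1 \leq \min(c^2,\eps/(2L))$. By Markov's inequality,
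\[ \tag{5.a} \mu_X(c \leq P_tf_0 \leq 1-c) \geq 2c. \]
Put $n = L\ell$. Choose $\beta > 0$ such that
\[ (1+\beta)\Big(\frac{3}{2Q}+\beta\Big) \leq \frac2Q \qquad \text{ and } \qquad (1+\beta)\Big(\frac\eps4+\beta\Big) \leq \frac\eps2, \]
and let $\delta$ be given by Lemma \ref{compare}. Finally choose $m_1 \geq 1$ with $2^{m_1} \geq n^2(n/\delta)^{2k}$, and put $\delta_1 = 8^{-m_1}\delta/n$.

\medskip
{\sc Step 2.} Choice of the translates.

As $\pi$ is mixing, the symmetric set
\[ F = \{h \in \Gamma : \vert\langle \pi(h)e_a,e_b\rangle\vert > \delta_1 \text{ for some } a,b \leq \ell\} \]
is finite. We choose $w_1,\dots,w_L \in \Gamma$, one after the other, such that
\begin{itemize}
\item $w_j^{-1}gw_i \notin F$ for $j < i$ and $g \in S^{m_1}$;
\item $w_i^{-1}gw_i \notin F$ for $g \in S^{m_1} \setminus \Gamma_f$.
\end{itemize}
The first condition excludes finitely many values of $w_i$. The second one excludes finitely many cosets of centralizers, all of infinite index. By B.~H.~Neumann's lemma \cite{Neu}, an infinite group is not a finite union of cosets of subgroups of infinite index, so the choice is possible.

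Let $\xi_1,\dots,\xi_n$ be the unit vectors $\pi(w_i)e_a$, for $i \leq L$ and $a \leq \ell$. Define the symmetric function $\psi(g) = \max_{u,v} \vert\langle \pi(g)\xi_u,\xi_v\rangle\vert$. By construction,
\[ \tag{5.b} \vert\langle \xi_u,\xi_v\rangle\vert \leq \delta_1 \ \text{ for } u \neq v, \qquad \psi(g) \leq \delta_1 \ \text{ for } g \in S^{m_1} \setminus \Gamma_f. \]

\medskip
{\sc Step 3.} The labels.

Let $X_0$ be the set of $x' \in X$ such that $P_tf_0(w_i^{-1}x') \in [c,1-c]$ for at least $cL$ values of $i$. Put
\[ U(y) = \sum_{i=1}^L \one_B(w_i^{-1}y) \bmod Q, \qquad
U'(\omega) = \begin{cases} \sum_{i=1}^L f_0(w_i^{-1}x_t) \bmod Q & \text{if } x' \in X_0, \\ * & \text{otherwise,} \end{cases} \]
and
\[ B_m = B_m^0 \cup \Gamma_f \cup B_m^1, \qquad \text{where } B_m^1 = \{g : \psi(g) > 8^{-m}\delta/n\}. \]

\emph{Proof of} (L1). Whether $x'$ belongs to $X_0$ depends only on the vector $(x'(\xi_u))_{u \leq n}$. If this vector had law $\gamma_n$, the complement of $X_0$ would have probability at most $\eps/4$, by (5.a) and the choice of $L$. By (5.b) its covariance is within $\delta$ of the identity, so Lemma \ref{compare} gives $\mu_X(X \setminus X_0) \leq \eps/2$. Hence
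\[ \PP(U' \neq U(y)) \leq \eps/2 + L\Vert f - f_0\Vert_1 \leq \eps. \]

\emph{Proof of} (L2). Let $\phi(g) = n^{-2}\sum_{u,v}\langle \pi(g)\xi_u,\xi_v\rangle^{2k}$, which belongs to $\cC(\sigma)$. For $m \leq m_1$ we have $B_m^1 \cap S^m \subset \Gamma_f$, by (5.b). For $m > m_1$,
\[ \one_{B_m^1} \leq (8^mn/\delta)^{2k}\, n^2 \phi \leq 2^m8^{2km}\phi \leq 32^{2km}\phi. \]
Together with (3.a), this gives in both cases
\[ \one_{B_m} \leq K^m \cdot \tfrac13(\phi_0 + \one_{\Gamma_f} + \phi) \quad \text{ on } S^m. \]

\emph{Proof of} (L3). Let $g_0,g_1,\dots$ be as in (L3), and consider the vectors $\pi(g_j)^{-1}\xi_u$, for $j \in J$ and $u \leq n$. In each row of their Gram matrix, the absolute values of the off-diagonal entries add up to at most
\[ n\delta_1 + 2\sum_{m \geq 1} 8^{-m}\delta \leq \frac\delta8 + \frac{2\delta}7 < \delta. \]
So Lemma \ref{compare} applies to the vectors $G_j = (x''(\pi(g_j)^{-1}\xi_u))_{u \leq n}$, $j \in J$.

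Fix $x'$. If $g_jx' \notin X_0$ for some $j \in J$, the event in (L3) is empty. Otherwise, the condition $U'(g_j\omega) = a_j$ has the form $G_j \in C_j$ for some Borel set $C_j \subset \R^n$. When $G_j$ is given the law $\gamma_n$, the $L$ terms in the sum defining $U'(g_j\omega)$ become independent, with means $P_tf_0(w_i^{-1}g_jx')$. So $\gamma_n(C_j) \leq 3/(2Q)$, by the choice of $L$ and the definition of $X_0$. Lemma \ref{compare} and the choice of $\beta$ now bound the conditional probability by $(2/Q)^{\vert J\vert}$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem C]
Let $Y$ be a free factor and let $\sigma$ be as in Proposition \ref{labelsY}.

If $\pi^{\otimes k}$ is tempered then so is $\sigma$. The proof of Theorem A applies to $Y$, with Proposition \ref{labelsY} in place of Lemma \ref{labelsX}.

If $\pi$ is non-amenable, take $k = 1$. The group $\Gamma$ is then non-amenable, so the tempered representation $\lambda_{\Gamma/\Gamma_f}$ is non-amenable. By Lemma \ref{gap}(2), $\sigma$ has spectral gap along $\cR_Y$. Since $Y$ is ergodic, Corollary \ref{freegroup} gives the conclusion of Theorem B.

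Finally, the regular representation is mixing and tempered, and every Bernoulli shift is a factor of its Gaussian action.
\end{proof}

\end{document}
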